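\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ZI}{\cZ_{\mathrm I}}
\newcommand{\ZII}{\cZ_{\mathrm{II}}}
\newcommand{\Zeq}{\cZ_{\mathrm{eq}}}
\newcommand{\Zmer}{\cZ_{\mathrm{mer}}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}
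\newcommand{\dd}{\mathrm d}

\title{Positive Sectional Curvature near Every Bi-invariant Metric on \(S^3\times S^3\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every product of two round three-spheres, with arbitrary radii, is shown to
be a \(C^\infty\) limit of metrics with strictly positive sectional
curvature. Hopf's sign conjecture therefore fails in every neighborhood of
every bi-invariant metric on \(S^3\times S^3\). The proof uses no computer
calculation.
\end{abstract}

\section{Introduction}

A basic question about positive sectional curvature is which nonnegatively
curved metrics can be approximated by positively curved ones. Products of
round spheres are the first case to consider. They are Einstein and
symmetric, and each of their zero-curvature planes is tangent to a totally
geodesic flat torus.

Products of spheres have recently supplied counterexamples to two
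conjectures of Hopf. Brendle and Hung~\cite{BH} found a positively curved
metric on \(S^2\times S^2\). Guo, Fang, and Lu~\cite{GFL} found one on
\(S^3\times S^3\), so that positive curvature in even dimensions does not
force a positive Euler characteristic. Li and Petersen~\cite{LP} treat
\(S^n\times S^n\) for \(2\le n\le7\), with both projections Riemannian
submersions. Wulle~\cite{W} obtains \(SU(2)\)-invariant examples for
\(n=6,7\), and Li, Petersen, and Wulle~\cite{LPW} treat \(n=15\). A
second-order construction on \(S^3\times S^3\) is given in~\cite{SV}.

Whether the product metric itself can be approximated is a separate
problem, which goes back to Bourguignon, Deschamps, and
Sentenac~\cite{BDS}. A totally geodesic flat torus prevents positivity at
first order~\cite{Strake}. For the unit round product on \(S^2\times S^2\),
the problem was solved affirmatively by Burago and Qiu~\cite{BQ}; theirs is
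the result closest to the present one. On \(S^3\times S^3\) there is an
additional family of flat tori, formed by great circles in orthogonal
planes. The constructions in~\cite{GFL,SV} start from Cheeger deformations
at a definite distance from the product. In fact, the coefficient which
removes the orthogonal tori in~\cite{GFL} is negative at the two smaller
Cheeger parameters tested in the appendix of that paper. As far as we know,
positively curved metrics converging to a product have not previously been
found on a manifold of Euler characteristic zero.

\begin{theorem}\label{thm:main}
For all \(r_1,r_2>0\), the round product metric on
\(S^3(r_1)\times S^3(r_2)\) is the \(C^\infty\) limit of a sequence of
Riemannian metrics with strictly positive sectional curvature.
\end{theorem}

These products are exactly the bi-invariant metrics on
\(SU(2)\times SU(2)\). Taking \(r_1=r_2=1\) gives, for each \(\delta>0\), a
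counterexample to Hopf's sign conjecture with
\[
 0<\sec<1+\delta,\qquad |\mathrm{Ric}-2g|<\delta,\qquad |\nabla R|<\delta.
\]
The theorem strengthens the main result of~\cite{GFL} on the same manifold.
It does not decide whether the sign conjecture fails in every even
dimension at least six. It also does not provide an analytic curve of
positively curved metrics issuing from the product.

We replace the Cheeger background by a family of cometrics which, up to
Casimir terms, are Hamiltonians of the classical Gaudin
model~\cite{Gaudin}. A residue calculation shows that they are
nonnegatively curved. They can be chosen so close to the product, and with
such unequal coupling strengths, that height functions remove the surviving
orthogonal tori. The tori formed by two copies of one great circle are then
treated by three tensors, each responsible for part of that family. Three
tori remain. A last perturbation makes the flat surfaces drift away from
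them, after which a linear correction suffices.

The minimization over nearby points and planes is that of Brendle and
Hung~\cite{BH}. The use of height functions, and of one tensor that is
invisible on the tori treated by another, follows~\cite{GFL}. The expansion
of invariant curvature along a linear path of cometrics is due to Huizenga
and Tapp~\cite{HT}. The positive term produced by the height functions is
the one in the curvature condition for connection metrics in~\cite{CDR}.

\medskip
\noindent\textbf{Paper organization.}
Section~\ref{sec:prelim} introduces momenta and the perturbation formulas.
Section~\ref{sec:construction} lists the ingredients of the metric.
Section~\ref{sec:background} studies the background,
Section~\ref{sec:second} estimates the second-order coefficient, and
Section~\ref{sec:completion} removes the last three tori.

\section{Preliminaries and notation}\label{sec:prelim}

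\subsection{Momenta and lifts}
Let \(M=S^3\times S^3\), with points written as pairs of unit quaternions
\(p=p_0+\bp\), \(q=q_0+\bq\). The group \(G=SU(2)^4\) acts by
\((g_1pg_2^{-1},g_3qg_4^{-1})\). Let \(\pi:G\to M\) be the orbit map of
\((1,1)\). Associating to \(a\in\R^3\) the imaginary quaternion \(a/2\)
identifies \(\fg\) with \((\R^3)^4\), with the componentwise cross product
as bracket. We identify \(\fg\) with \(\fg^*\) by the Euclidean product.

In the right trivialization, a covector \((\xi,\eta)\) at \((p,q)\) pulls
back to
\[
 x=(x_1,x_2,x_3,x_4)=\tfrac12(\xi\bar p,\,-\bar p\xi,\,\eta\bar q,\,-\bar q\eta).
\]
We call such covectors horizontal. For any \(x\in\fg\), put
\[
 u=x_1+x_2,\quad u'=x_1-x_2,\quad v=x_3+x_4,\quad v'=x_3-x_4,
 \quad J=u+v,\quad J'=u'+v'.
\]
For horizontal covectors, \(u=\bp\times\boldsymbol\xi\) and
\(u'=p_0\boldsymbol\xi-\xi_0\bp\). Hence
\begin{equation}\label{eq:momenta}
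 u\cdot u'=0,\qquad |u|^2+|u'|^2=|\xi|^2,\qquad \bp\times u'=p_0u,
\end{equation}
and likewise on the second factor. Simultaneous conjugation of \(p\) and
\(q\) gives an action of \(SO(3)\) which rotates all these vectors.

Cometrics and their variations are regarded as fiberwise quadratic
functions on \(T^*M\); we write \(h(x,y)\) for the polarization of \(h\).
The round product in Theorem~\ref{thm:main} has cometric
\(\langle\lambda x,x\rangle\), where
\[
 \lambda=\operatorname{diag}(\lambda_1,\lambda_1,\lambda_2,\lambda_2),
 \qquad \lambda_i=2/r_i^2.
\]
A \emph{lift} of a quadratic function on \(T^*M\) is a quadratic form in
\(x\in\fg\), with coefficients depending on \((p,q)\), which agrees with it
on horizontal covectors.

Let \(\cN=\operatorname{Gr}_2(T^*M)\). Given a cometric and a positive
definite lift, let \(\cK_M\) and \(\cK_G\) be the curvature numerators
\(\langle R(X,Y)Y,X\rangle\) on \(M\) and \(G\). Here \(X,Y\) are dual to a
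basis \(x,y\) of the covector plane, taken orthonormal for the unit round
product. Since \(\pi\) is a Riemannian submersion, O'Neill's
formula~\cite{ON} gives
\begin{equation}\label{eq:oneill}
 \cK_M\ge\cK_G\quad\text{on }\cN,\quad\text{for every lift}.
\end{equation}
We also evaluate \(\cK_G\) on pairs that are not horizontal.

A plane is \emph{split} if it has a basis \(x=(\xi,0)\), \(y=(0,\eta)\)
with \(|\xi|=|\eta|=1\). For such a pair, \(u,u'\) always refer to \(x\),
and \(v,v'\) to \(y\). The map to \((x_1,x_2,y_3,y_4)\in(S^2)^4\) is a
submersion whose fibers are products of great circles. The tangent space of
\(\cN\) at a split plane is the sum of the split variations and the
four-dimensional space of \emph{tilts}. A tilt adds to \(x\) a covector of
the second factor orthogonal to \(\eta\), and to \(y\) a covector of the
first factor orthogonal to \(\xi\).

\subsection{Minimization normal to the zero set}\label{sec:minimum}
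Let \(\cK_t\) be a smooth family of functions on \(\cN\). Suppose that
\(\cK_0\), \(\dd\cK_0\), and \(\partial_t\cK_t|_{t=0}\) vanish on a compact
submanifold \(\cZ\), and that \(\cK_0\) has positive definite normal
Hessian there. For \(\Pi\in\cZ\), let \(\cB_\Pi(\nu)\) be the coefficient
of \(t^2\) in \(\cK_t\) along a curve through \(\Pi\) with velocity
\(\nu\). It depends only on \(\nu\) modulo \(T_\Pi\cZ\). By the implicit
function theorem, the minimum of \(\cK_t\) on the normal disk at \(\Pi\) in
a fixed small tube is
\[
 t^2\cQ(t,\Pi),\qquad \cQ(0,\Pi)=\min_\nu\cB_\Pi(\nu).
\]
The function \(\cQ\) is smooth, and depends smoothly on any further
parameters for which the hypotheses hold. This is the reduction used
in~\cite{BH,GFL}.

\subsection{Flats and linearization}
A \emph{flat} is an immersed totally geodesic flat surface, not necessarily
closed. Let \(X,Y\) be parallel fields on it, dual to \(x,y\). By the
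Codazzi equation, its tangent planes are critical for curvature among
planes at the same point. By the Gauss equation, a variation \(h\) of the
cometric therefore changes the curvature numerator at first order by
\begin{equation}\label{eq:L}
 \cL h=\tfrac12X^2h(y,y)+\tfrac12Y^2h(x,x)-XYh(x,y).
\end{equation}
On a horizontal flat in \(G\), this is the same for \(\cK_M\) and for
\(\cK_G\), whatever the lift.

\begin{lemma}\label{lem:flat}
Let \(\langle\Psi x,x\rangle\) be a right-invariant, \(SO(3)\)-invariant
cometric on \(G\). Let \(\kappa=(a,a,a,a)\). Suppose that
\[
 \Psi x=\hat x+a_1\kappa,\qquad \Psi y=\hat y+a_2\kappa,
\]
where \(a_1,a_2\in\R\), the vectors \(x,y\) are independent, and
\(x,y,\hat x,\hat y\) commute. Then for every \(g_0\in G\),
\[
 g(s_1,s_2)=\exp\bigl((a_1s_1+a_2s_2)\kappa\bigr)\exp(s_1\hat x+s_2\hat y)g_0
\]
is a flat. Its coordinate fields are dual to the images of \(x,y\) under
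the rotation \(\Ad\exp((a_1s_1+a_2s_2)\kappa)\).
\end{lemma}

\begin{proof}
The last assertion follows by differentiation. The geodesic equation says
that \(\Ad_{g^{-1}}\) of the momentum is constant. This holds along every
straight line in the \((s_1,s_2)\)-plane, and the induced metric is
constant.
\end{proof}

If \(x,y\) are horizontal at one point, the flat is horizontal and projects
to a flat in \(M\). We call \(x,y\) \emph{coaxial} if all their components
are parallel to one vector. The lemma then applies with \(\kappa=0\), and
\(x,y\) are constant along the flat.

\begin{lemma}\label{lem:invisible}
Let \(T\) be a flat of a nonnegatively curved metric. Suppose that the
function \(h\) and its differential vanish at all covectors dual to
\(TT\). Adding \(th\) to a path of cometrics whose first curvature
variation vanishes on \(T\) does not change \(\cB_\Pi\) at the planes of
\(T\).
\end{lemma}

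\begin{proof}
The corresponding metric variation \(k\) satisfies \(k(X,\cdot)=0\) and
\((\nabla k)(X,X)=0\) for \(X\in TT\). Adding it leaves the induced metric
of \(T\) unchanged through order two. It leaves the second fundamental
form, and the plane dual to \(\Pi\), unchanged through order one.

Now displace \(T\) by a variation of size \(s\). The restriction of \(k\)
to the displaced surface is \(O(s^2)\), with its derivatives. The second
fundamental form and its variation under \(k\) are both \(O(s)\). By the
Gauss equation, the first curvature variation due to \(h\) is \(O(s^2)\),
so its differential vanishes at the planes of \(T\). Together with the
first paragraph, this proves the claim.
\end{proof}

\section{Construction of the metric}\label{sec:construction}

\subsection{The background and its zero set}
Let \(\tau>0\) be small, and put \(\eps=\tau^2\) and
\(F(z)=z+z^2+2z^3\). For \(|\gamma|\le1\), take the nodes
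\[
 (z_1,z_2,z_3,z_4)=\eps(\gamma+1,\ \gamma-1,\ -\gamma+1,\ -\gamma-1).
\]
Let \(\beta\) be the operator on \(\fg\) given by the divided differences
of \(F\):
\[
 \beta_{ij}=1+z_i+z_j+2(z_i^2+z_iz_j+z_j^2).
\]
Define
\[
 H^\gamma=\langle\lambda x,x\rangle+\tau\langle\beta x,x\rangle.
\]
The background is
\begin{equation}\label{eq:H0}
 H^0=\langle\lambda x,x\rangle
 +\tau\bigl((1+4\eps^2)|J|^2+2\eps J\cdot J'+2\eps^2|J'|^2\bigr).
\end{equation}
We will show that its zero-curvature planes are the following split planes,
up to the signs of \(x,y\). Here \(n\in S^2\).
\begin{align*}
 \ZI&:\ (v,v')=(u,u'),\\
 \ZII^1&:\ (u,u',v,v')=(n,0,0,n),\\
 \ZII^2&:\ (u,u',v,v')=(0,n,n,0).
\end{align*}
Put \(\ZII=\ZII^1\cup\ZII^2\). On \(\ZI\), both covectors are tangent to
the great circle in one two-plane \(L\subset\R^4\). On \(\ZII\), the two
circles are orthogonal. Inside \(\ZI\) we distinguish the equators
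\(\Zeq=\{u'=0\}\) and the meridians \(\Zmer=\{u=0\}\). The pairs in
\(\ZII\cup\Zeq\cup\Zmer\) are coaxial.

Let \(e_1,e_2,e_3\) be the standard basis of \(\R^3\), and let
\(L_i=\operatorname{span}\{1,e_i\}\). The half-turn about \(e_i\) has fixed
set \(T_i=(L_i\cap S^3)^2\). Let \(\cT\subset\Zmer\) be the set of planes
of these three tori.

\subsection{The first-order tensors}
Varying \(\gamma\) will remove the planes of \(\ZI\) away from
\(\Zeq\cup\Zmer\). For \(\Zeq\), \(\ZII^1\), and \(\ZII^2\), respectively,
we use
\begin{equation}\label{eq:heights}
 h_1=\bp\cdot(u\times v'+u'\times v),\qquad
 h_2=\bp\cdot(u'\times v'),\qquad
 h_3=\bq\cdot(u'\times v').
\end{equation}
By \eqref{eq:momenta}, \(h_2=p_0\,u\cdot v'\) and \(h_3=-q_0\,u'\cdot v\)
on \(M\).

We need two lifts of these tensors. The \emph{polynomial lift} is given by
\eqref{eq:heights}. The \emph{basic lift} of \(h_1\) or \(h_2\) is obtained
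by first projecting \((x_1,x_2)\) orthogonally to the horizontal covectors
at \(p\). For \(h_3\), project \((x_3,x_4)\) instead. The coefficients of
either lift depend only on \(p\) for \(h_1,h_2\), and only on \(q\) for
\(h_3\).

For \(\Zmer\), let \(S=\operatorname{diag}(1,2,3)\), and put
\[
 u_\gamma=u'-\gamma u,\qquad v_\gamma=v'+\gamma v,\qquad
 \rho_1=\beta_{12},\qquad \rho_2=\beta_{34}.
\]
At \(\gamma=0\), both \(\rho_i\) equal \(\rho=1+2\eps^2\). Define
\begin{equation}\label{eq:phi}
 \varphi^\gamma=\tau\Bigl(\frac{\rho_1}{\rho_2}\,Su_\gamma\cdot u_\gamma
            -\frac{\rho_2}{\rho_1}\,Sv_\gamma\cdot v_\gamma\Bigr).
\end{equation}
Both \(H^\gamma\) and \(\varphi^\gamma\) are always lifted by their
defining formulas.

\subsection{The second-order corrections}
In the next lemma, proved in Section~\ref{sec:corrections}, \(\cL\) refers
to \(H^0\).

\begin{lemma}\label{lem:corrections}
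There are smooth quadratic functions \(k_0,\dots,k_5\) on \(T^*M\) with the
following properties. They are invariant under the three half-turns, vanish
on the covectors of the planes in \(\cT\), and satisfy \(\cL k_j=0\) on
\(\ZII\). On \(\ZI\),
\begin{gather*}
 \cL k_0=|u|^2\,Su'\cdot u,\\
 \cL k_1=p_0|u|^2,\quad \cL k_2=p_0|u|^2|u'|^2,\quad
 \cL k_3=q_0|u|^2,\quad \cL k_4=q_0|u|^2|u'|^2.
\end{gather*}
Moreover, \(\cL k_5=0\) on \(\Zeq\cup\Zmer\), and \(\cL k_5\ge|u|^2\) near
\(\cT\) in \(\ZI\).
\end{lemma}

\subsection{The complete metric}
For constants \(\mu_1,\dots,\mu_4,\Lambda>0\) and \(c_0,\dots,c_4\in\R\),
set
\[
 h=\mu_2\bigl(h_1+\mu_1(h_2+h_3)\bigr),\qquad k=\sum_{j=0}^4c_jk_j.
\]
Let \(S'\) be the \(3\times3\) matrix with all entries equal to one, and
define
\begin{equation}\label{eq:metric}
\begin{split}
 H_{t,\sigma}={}&H^{\Lambda t}+t(\varphi^{\Lambda t}+h)+t^2(\Lambda k+\mu_3k_5)\\
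 &+\sigma\bigl(S'J'\cdot J'-t^2\mu_4\,S'u'\cdot u'\bigr).
\end{split}
\end{equation}

\begin{theorem}\label{thm:construction}
For every sufficiently small \(\tau>0\), the constants can be chosen so
that the following holds. For every sufficiently small \(t>0\) there is
\(\sigma_0>0\) such that \(H_{t,\sigma}\) is the cometric of a positively
curved metric whenever \(0<\sigma<\sigma_0\).
\end{theorem}

\section{Geometry of the background}\label{sec:background}

\subsection{An exact curvature formula}
For the moment, let \(\beta\) be any symmetric operator on \(\fg\) for
which \(\Psi=\lambda+\tau\beta\) is positive definite. For \(x,y\in\fg\),
put
\begin{gather*}
 w=[x,y],\qquad A_\pm=[\beta x,y]\pm[x,\beta y],\qquad B=[\beta x,\beta y],\\
 P=[\beta x,x],\qquad P'=[\beta y,y],\qquad N=B-\beta A_+,
\end{gather*}
and
\begin{equation}\label{eq:delta}
 \delta=\tfrac34\langle\beta A_+,A_+\rangle+\tfrac14\langle\beta A_-,A_-\rangle
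 -\langle\beta P,P'\rangle-\langle A_+,B\rangle.
\end{equation}

\begin{lemma}\label{lem:exact}
With \(V=\lambda^2w+\tau^2N\), the right-invariant cometric \(\Psi\) has
\begin{equation}\label{eq:exact}
 \cK_G(x,y)=\langle\lambda^3w,w\rangle-\tfrac34\langle\Psi^{-1}V,V\rangle+\tau^3\delta.
\end{equation}
\end{lemma}

\begin{proof}
Put \(X=\Psi x\) and \(Y=\Psi y\). P\"uttmann's formula for invariant
metrics~\cite{P,HT} reads
\begin{align*}
 \cK_G={}&\tfrac12\langle[X,y]+[x,Y],[X,Y]\rangle
        -\tfrac34\langle\Psi^{-1}[X,Y],[X,Y]\rangle\\
 &+\tfrac14\langle\Psi([X,y]-[x,Y]),[X,y]-[x,Y]\rangle
        -\langle\Psi[X,x],[Y,y]\rangle.
\end{align*}
Here \([X,y]+[x,Y]=2\lambda w+\tau A_+\) and
\[
 [X,Y]=\lambda^2w+\tau\lambda A_++\tau^2B=\tau\Psi A_++V.
\]
The remaining brackets are \(\tau A_-\), \(\tau P\), and \(\tau P'\). The
identity
\begin{equation}\label{eq:jacobi}
 (a\times b)\cdot(c\times d)=(a\times c)\cdot(b\times d)-(a\times d)\cdot(b\times c)
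\end{equation}
gives \(\frac14|A_-|^2-P\cdot P'=\frac14|A_+|^2-B\cdot w\) in each of the
four components. After substitution, the terms of orders \(\tau\) and
\(\tau^2\) outside \(\langle\Psi^{-1}V,V\rangle\) cancel, and
\eqref{eq:exact} remains.
\end{proof}

Return to the divided differences of \(F\). Expand at infinity
\[
 x(z)=\sum_i\frac{x_i}{z-z_i},\qquad
 Z(z)=x(z)\times y(z)=\sum_{j\ge1}Z_jz^{-j-1}.
\]
Write \(\mathbf Z=(Z_1,Z_2,Z_3)\), and define the positive definite form
\begin{equation}\label{eq:D}
 D(\mathbf Z)=|Z_1+\tfrac32Z_2+3Z_3|^2
   +\tfrac34|Z_2+\tfrac{10}3Z_3|^2+\tfrac23|Z_3|^2.
\end{equation}

\begin{proposition}\label{prop:nonnegative}
For \(H^\gamma\), the numerator \(\cK_G\) is a quadratic form
\(\cA(w,\mathbf Z)\). For small \(\tau\),
\begin{equation}\label{eq:lower}
 \cA\ge\tfrac18\langle\lambda^3w,w\rangle+\tau^3\bigl(D(\mathbf Z)-C\tau|\mathbf Z|^2\bigr)
 \ge c_*\bigl(|w|^2+\tau^3|\mathbf Z|^2\bigr),
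\end{equation}
where \(C,c_*>0\) are independent of \(\tau\) and \(\gamma\).
\end{proposition}

\begin{proof}
Write \((\cdot)_+\) for the polynomial part of a Laurent series,
\((\cdot)_-\) for the rest, and \(\Res\) for the coefficient of
\(z^{-1}\). The components of \(\beta x\) are the values of \((Fx)_+\) at
the nodes. If an element of \(\fg\) is given by the values of a polynomial
\(\Omega\), then its pairing with \(y\) is \(\Res\Omega\cdot y\), and its
bracket with \(y\) has series \((\Omega\times y)_-\). In particular,
\(\langle\beta x,y\rangle=\Res F\,x\cdot y\).

Put \(\tilde x=(Fx)_-\), \(\tilde y=(Fy)_-\), \(\tilde Z=(FZ)_-\),
\(\hat Z=(FZ)_+\), and
\(\Sigma_\pm=\tilde x\times y\pm x\times\tilde y\). The series of
\(A_+,A_-,P,P'\) are
\[
 2\tilde Z-\Sigma_+,\qquad -\Sigma_-,\qquad
 -\tilde x\times x,\qquad -\tilde y\times y.
\]
The element \(B\) is given by the polynomial
\begin{equation}\label{eq:B}
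 (Fx)_+\times(Fy)_+=F^2Z-F\Sigma_++\tilde x\times\tilde y.
\end{equation}
Hence \(N\) is given by \((F^2Z-2F\tilde Z)_+\). Substituting in
\eqref{eq:delta} and applying \eqref{eq:jacobi} to the series gives
\[
 \delta=\Res\bigl(3F\tilde Z\cdot\tilde Z-2F^2\tilde Z\cdot Z
   +(F\Sigma_+-\tilde x\times\tilde y)\cdot\hat Z\bigr).
\]
Since \eqref{eq:B} is a polynomial, the last term has the same residue as
\(F^2Z\cdot\hat Z\). Therefore
\begin{equation}\label{eq:residue}
 \delta=\Res F\,\tilde Z\cdot(\tilde Z-\hat Z).
\end{equation}
Thus \(N\) and \(\delta\) depend only on finitely many \(Z_j\).

The terms of \(Z(z)\) with two different indices become polynomials when
multiplied by \(\prod(z-z_i)\). Their coefficients therefore satisfy a
recurrence of order four with coefficients \(O(\eps)\). The other terms are
\(w_i/(z-z_i)^2\). It follows that each \(Z_j\) with \(j\ge4\) is a linear
combination of \(Z_1,Z_2,Z_3\) and the \(w_i\), with coefficients
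\(O(\eps)\).

If these higher coefficients are omitted, then
\(\hat Z=2Z_1z+Z_1+2Z_2\) and \(\tilde Z=az^{-1}+bz^{-2}+Z_3z^{-3}\),
where \(a=Z_1+Z_2+2Z_3\) and \(b=Z_2+Z_3\). Formula \eqref{eq:residue}
becomes
\begin{multline*}
 |a|^2+2a\cdot b+2|b|^2+4a\cdot Z_3-(Z_1+2Z_2)\cdot b-(3Z_1+2Z_2)\cdot Z_3\\
 =|Z_1|^2+3Z_1\cdot Z_2+6Z_1\cdot Z_3+3|Z_2|^2+14Z_2\cdot Z_3+18|Z_3|^2,
\end{multline*}
which is \(D(\mathbf Z)\). Hence
\(\delta=D(\mathbf Z)+O(\eps)(|w|^2+|\mathbf Z|^2)\) and
\(N=O(|w|+|\mathbf Z|)\). Now \eqref{eq:exact} implies \eqref{eq:lower}.
\end{proof}

\subsection{The zero planes and their flats}
For \(x=(x_1,x_2,0,0)\) and \(y=(0,0,y_3,y_4)\), we have
\[
 x(z)=\frac{uz+\eps u_\gamma}{(z-z_1)(z-z_2)},\qquad
 y(z)=\frac{vz+\eps v_\gamma}{(z-z_3)(z-z_4)}.
\]
Consequently,
\begin{equation}\label{eq:splitZ}
\begin{gathered}
 Z_1=u\times v,\qquad Z_2=\eps(u\times v_\gamma+u_\gamma\times v),\\
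 Z_3=\eps^2\bigl(u_\gamma\times v_\gamma+2(1+\gamma^2)Z_1\bigr).
\end{gathered}
\end{equation}

Suppose that \((v,v_\gamma)=(u,u_\gamma)\), and put
\(m(z)=uz+\eps u_\gamma\). Polynomial division gives
\[
 (Fx)_+=Q_1m+\rho_1u,\qquad (Fy)_+=Q_2m+\rho_2u,
\]
where \(Q_1,Q_2\) are the quotients of \(F\) by the two denominators. Each
\(x_i\) and \(y_i\) is a multiple of \(m(z_i)\). Lemma~\ref{lem:flat} thus
gives the following fact, whether or not the pair is horizontal:
\begin{equation}\label{eq:rotating}
\begin{minipage}{0.85\textwidth}
If \((v,v_\gamma)=(u,u_\gamma)\), then \(x,y\) belong to a flat of
\(H^\gamma\) through every point of \(G\). The fields \(X,Y\) rotate the
momenta with angular velocities \(\tau\rho_1u\) and \(\tau\rho_2u\).
\end{minipage}
\end{equation}

On \(\ZI\) we have \(Q_i=2z+1\). On each factor the values of \(Q_im\) are
\(4\eps^2(x_1,x_2)+2\eps(x_1,-x_2)\), and the second summand acts trivially
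on \(L\). Apart from the rotation in \eqref{eq:rotating}, the points
\(p,q\) therefore move on \(L\cap S^3\), and their angles
\(\alpha=(\alpha_1,\alpha_2)\) satisfy
\begin{equation}\label{eq:angles}
 X\alpha=\tfrac12(\lambda_1+4\tau\eps^2,\ 4\tau\eps^2),\qquad
 Y\alpha=\tfrac12(4\tau\eps^2,\ \lambda_2+4\tau\eps^2).
\end{equation}
Put \(\vartheta=\alpha_2-\alpha_1\). For a suitable origin of the angles,
\begin{equation}\label{eq:invariants}
 p_0=|u'|\cos\alpha_1,\qquad \langle p,q\rangle=\cos\vartheta,\qquad
 |\bp\times\bq|^2=|u|^2\sin^2\vartheta.
\end{equation}

\begin{proposition}\label{prop:zero}
For \(H^0\), both \(\cK_M\) and \(\cK_G\) are nonnegative on \(\cN\), with
zero set \(\ZI\sqcup\ZII\). The differential of \((w,\mathbf Z)\) is
injective on the normal bundle of this set. In particular, both normal
Hessians are positive definite.
\end{proposition}

\begin{proof}
The equation \(w=0\) says that both factor projections of the plane have
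rank at most one, so the plane is split. Its differential is injective on
tilts. By \eqref{eq:splitZ}, the equation \(\mathbf Z=0\) on split pairs is
linearly equivalent to
\[
 x_1\times y_3=0,\qquad x_2\times y_4=0,\qquad x_1\times y_4+x_2\times y_3=0.
\]
The first two equations have rank four at their zeros. Up to sign, they
give \((y_3,y_4)=(x_1,\pm x_2)\). With the plus sign, the third equation
holds and we obtain \(\ZI\). With the minus sign, it becomes
\(x_1\times x_2=0\), which has rank two at its zeros and gives \(\ZII\).
All these planes belong to flats. The assertions follow from
\eqref{eq:oneill} and \eqref{eq:lower}.
\end{proof}

The first variations of our tensors vanish on these flats. Indeed, the
polynomial lifts of the \(h_i\) have zero tangential components for coaxial
pairs, and for pairs with \((v,v')=(u,u')\). The tangential components of
\(\varphi^\gamma\) are constant on coaxial flats. On the flats
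\eqref{eq:rotating}, the weights in \eqref{eq:phi} make the two nonzero
terms of \eqref{eq:L} cancel, for every \(\gamma\). Finally,
\(\partial_\gamma H^\gamma\) has zero first variation because every
\(H^\gamma\) is nonnegatively curved.

\section{The second-order curvature coefficient}\label{sec:second}

In this section \(\sigma=0\). For a lifted first-order tensor
\(\psi^\gamma\), write
\[
 \cK_G(H^\gamma+s\psi^\gamma)=\cK_G(H^\gamma)+sK_1^\gamma+s^2K_2^\gamma+O(s^3).
\]
At a zero plane \(\Pi\), put
\[
 b=\dd K_1^0,\qquad e=\partial_\gamma K_1^\gamma|_{\gamma=0},\qquad d=K_2^0.
\]
The terms \(b,e\) are linear in \(\psi\), and \(d\) is quadratic. For
\eqref{eq:metric}, take \(\psi=\varphi+h\). The coefficient defined in
Section~\ref{sec:minimum} for \(\cK_G\) is then
\begin{equation}\label{eq:coefficient}
 \cB_\Pi(\nu)=\cA(\dot w,\dot{\mathbf Z})+b(\nu)+d+\Lambda(e+\cL k)+\mu_3\cL k_5.
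\end{equation}
Dots denote derivatives for the plane variation \(\nu\) and
\(\dot\gamma=\Lambda\). By \eqref{eq:oneill}, this is a lower bound for the
corresponding coefficient of \(\cK_M\). We may therefore use different
lifts on different parts of the zero set.

At a coaxial pair, \(\dot{\mathbf Z}\) does not depend on \(\Lambda\). On
\(\ZI\), consider a split variation, and let \(\Delta,\Delta'\) be the
derivatives of \(v-u\) and \(v'-u'\). By \eqref{eq:momenta}, they satisfy
\begin{equation}\label{eq:constraint}
 u\cdot\Delta'+u'\cdot\Delta=0,\qquad u\cdot\Delta+u'\cdot\Delta'=0.
\end{equation}
Equation \eqref{eq:splitZ} gives
\begin{equation}\label{eq:Zdot}
\begin{gathered}
 \dot Z_1=u\times\Delta,\qquad \dot Z_2=\eps(u\times\Delta'+u'\times\Delta),\\
 \dot Z_3=\eps^2\bigl(u'\times(\Delta'+2\Lambda u)+2\dot Z_1\bigr).
\end{gathered}
\end{equation}

\subsection{The height tensors}
Put \(\|\nu\|^2=|\dot w|^2+\tau^3|\dot{\mathbf Z}|^2\), computed with
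\(\Lambda=0\).

\begin{proposition}\label{prop:heights}
Use the basic lift of \(h_1\) on \(\Zeq\), of \(h_2\) on \(\ZII^1\), or of
\(h_3\) on \(\ZII^2\). There are \(d_0,C>0\) such that, for all small
\(\tau\),
\[
 d\ge d_0,\qquad |b(\nu)|\le C\sqrt\tau\,\|\nu\|.
\]
\end{proposition}

\begin{proof}
The third case follows from the second by exchanging the factors. In the
first two, \(x\) is tangent to the equator orthogonal to \(1\) and \(n\).

\emph{The product limit.} Let \(\tau=0\). The tensor is the pairing of
\(\xi\) with a one-form \(\theta^y\) on the first sphere, which depends
linearly on the momentum \(y\) of the second factor. At the given \(y\),
both cases give
\[
 \theta^y=p_0\,\omega_n,
\]
where \(\omega_n\) is dual to the rotation field about \(n\). Along the
equator, \(\theta^y\) vanishes, and
\(\iota_X\dd\theta^y=-\omega_n(X)\,\dd p_0\) is nonzero and parallel.

Complete the square in the lifted cometric by adding a multiple of
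\(s^2|\theta^y|^2\). This term has zero tangential components on the flat,
so it does not change \(b\) or \(d\). The result is a connection metric on
\(SU(2)^2\times SU(2)^2\to SU(2)^2\) with totally geodesic fibers. Its
connection form is a constant multiple of the pullback of \(s\theta\). The
vectors dual to \(x\) and \(y\) are horizontal and vertical for this
bundle.

By O'Neill's formulas~\cite{ON}, \(d\) is a positive multiple of
\(|\iota_X\dd\theta^y|^2\). The derivative \(b\) vanishes for a tilt of
\(x\), since the fibers are totally geodesic. For a tilt of \(y\) toward
\(X'\in TS^3\), it is a multiple of \((\nabla_X\dd\theta^y)(X,X')=0\). By
smoothness, \(d\ge d_0\) for small \(\tau\), and \(b=O(\tau)\) on unit
tilts.

\emph{Split variations.} Replace \eqref{eq:H0} by the smooth family
\[
 \langle\lambda x,x\rangle+\tau\bigl(a|J|^2+2J\cdot(\eps_1u'+\eps_2v')
 +2|\eps_1u'+\eps_2v'|^2\bigr),
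\]
with independent bounded parameters \(a,\eps_1,\eps_2\). The first
variation \(K_1\) vanishes at coaxial pairs. On split variations, \(b\) is
therefore a linear form in \(\dot u,\dot u',\dot v,\dot v'\in n^\perp\).

Suppose that \(\eps_1=0\), and that \(u,v,\eps_2v'\) are parallel to \(n\).
Lemma~\ref{lem:flat} applies with \(\kappa=(n,n,n,n)\) and with \(\hat y\)
supported on the second factor. Thus \(Y\) moves \((p,x,y)\) by a common
rotation, and \(Yh_i(x,y)=0\) for \(i=1,2\). Since
\(h_i(x,x)=h_i(y,y)=0\), formula \eqref{eq:L} shows that
\begin{equation}\label{eq:auxiliary}
 K_1=0\quad\text{if }\eps_1=0\text{ and }u,v,\eps_2v'\in\R n.
\end{equation}

The reflection \(p_0\mapsto-p_0\) lifts to
\((g_1,g_2)\mapsto(-g_2,g_1)\). It reverses \(u'\) and \(\eps_1\).
Likewise, the reflection \(q_0\mapsto-q_0\) reverses \(v'\) and \(\eps_2\).
Note that \(K_1\) depends only on \((p,x,y)\) and is even in \(y\).

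On \(\ZII^1\), each reflection reverses \(h_2\). The first shows that the
coefficient of \(\dot u'\) in \(b\) is even in \(\eps_1\), and that the
other three coefficients are odd. The second, followed by \(y\mapsto-y\),
shows that the coefficient of \(\dot v\) is even in \(\eps_2\), and that
the other three are odd. By \eqref{eq:auxiliary}, the coefficient of
\(\dot u'\) is then \(O(\eps_1^2\eps_2)\). Since \(b\) vanishes on
\(T\ZII^1\), we obtain for \(H^0\)
\[
 |b|\le C\bigl(\eps|\dot v|+\eps^2|\dot v'-\dot u|+\eps^3|\dot u'|\bigr).
\]

On \(\Zeq\), the product of the reflections reverses \(h_1\). Take
\(\eps_1=\eps_2=\eps\). The coefficients of \(\dot u,\dot v\) are odd in
\(\eps\). Those of \(\dot u',\dot v'\) are even, and vanish at \(\eps=0\)
by \eqref{eq:auxiliary}. Since \(b\) vanishes on \(T\ZI\),
\[
 |b|\le C\bigl(\eps|\dot v-\dot u|+\eps^2|\dot v'-\dot u'|\bigr).
\]

In both cases \eqref{eq:splitZ} gives \(|b|\le C\eps|\dot{\mathbf Z}|\) on
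split variations. The size of a tilt is comparable to \(|\dot w|\). Hence
\(|b(\nu)|\le C(\tau|\dot w|+\eps|\dot{\mathbf Z}|)\) in general. Since
\(\eps=\tau^2\), the claim follows.
\end{proof}

We take \(\tau\) so small that, in each of the three cases,
\begin{equation}\label{eq:margin}
 \tfrac14c_*\|\nu\|^2+b(\nu)+d\ge\tfrac12d_0\qquad\text{for all }\nu.
\end{equation}

\subsection{The meridians}
\begin{lemma}\label{lem:meridian}
At a plane of \(\Zmer\) with \(u'=v'=n\), put \(a=n\times Sn\). Then
\(\dot Z_1=0\). For \(\psi=\varphi+h\), with polynomial lifts,
\begin{equation}\label{eq:meridian}
 b(\nu)+d=\tau^3\bigl(|a|^2+2a\cdot\dot Z_3\bigr)
 +O(\eps)\bigl(\tau^3|a|^2+\|\nu\|^2\bigr).
\end{equation}
The implied constant is independent of \(\tau\) and \(h\).
\end{lemma}

\begin{proof}
Along the flat, \(\bp\) and \(\bq\) are parallel to \(n\). The triple
products \eqref{eq:heights} therefore vanish to second order, and
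Lemma~\ref{lem:invisible} lets us omit \(h\). We apply \eqref{eq:exact}
with \(\beta\) perturbed by the operator of \(\varphi^0/\tau\). All the
brackets vanish at the given pair, so only their first derivatives matter.

Write an element of \(\fg\) on one factor as
\((\Omega+\Omega',\Omega-\Omega')\). Its bracket with momenta \((u,u')\)
has momenta
\begin{equation}\label{eq:bracket}
 (\Omega\times u+\Omega'\times u',\ \Omega\times u'+\Omega'\times u).
\end{equation}
For \(\beta x\), we have
\((\Omega,\Omega')=((1+4\eps^2)J+\eps J',\ \eps J+2\eps^2J')\) on both
factors.

Let \(\Delta,\Delta'\) be the derivatives of \(J(y)-J(x)\) and
\(J'(y)-J'(x)\) along \(\nu\), with tilts allowed. Then
\(\dot{\mathbf Z}=(0,\eps n\times\Delta,\eps^2n\times\Delta')\). With
\(\beta\) fixed, \eqref{eq:bracket} gives
\begin{align*}
 J(\dot A_+)&=2\dot Z_2+4\dot Z_3,&
 \eps J'(\dot A_+)&=(1+6\eps^2)\dot Z_2+2\dot Z_3,\\
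 J(\dot P'-\dot P)&=0,&
 \eps J'(\dot P'-\dot P)&=-(1+2\eps^2)\dot Z_2.
\end{align*}
The perturbation adds \((\Omega,\Omega')=(0,Sn)\) to \(\beta x\) on the
first factor, and \((0,-Sn)\) to \(\beta y\) on the second. It does not
change \(\dot A_\pm\). It adds \(u=-a\) to \(\dot P\) and \(v=a\) to
\(\dot P'\). It adds \((\Omega,\Omega')=-(2\eps^2a,\eps a)\) to \(\dot B\)
on both factors. By \eqref{eq:delta}, the second coefficient of \(\delta\)
increases by
\begin{multline*}
 (1+4\eps^2)|a|^2+a\cdot\eps J'(\dot P'-\dot P)+a\cdot(2\eps^2J+\eps J')(\dot A_+)\\
 =(1+4\eps^2)|a|^2+a\cdot\bigl(8\eps^2\dot Z_2+(2+8\eps^2)\dot Z_3\bigr).
\end{multline*}
The change in \(\dot N\) is \(O(\eps|a|)\). Now \eqref{eq:exact} gives
\eqref{eq:meridian}.
\end{proof}

Let \(Y_1,Y_2,Y_3\) be the three vectors squared in \eqref{eq:D}. Then
\[
 Z_3-\tfrac3{10}Z_1=-\tfrac3{10}Y_1+\tfrac9{20}Y_2+\tfrac25Y_3.
\]
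The Cauchy--Schwarz inequality gives
\(|Z_3-\frac3{10}Z_1|^2\le\frac35D(\mathbf Z)\). Hence the form
\begin{equation}\label{eq:definite}
 D(\mathbf Z)+|a|^2+2a\cdot Z_3-\tfrac35\,a\cdot Z_1
\end{equation}
is positive definite in \((\mathbf Z,a)\). We fix \(\tau\) so small that
the error terms in \eqref{eq:lower} and \eqref{eq:meridian} do not affect
this conclusion. All later constants may depend on \(\tau\).

\subsection{The terms linear in \texorpdfstring{\(\Lambda\)}{Lambda}}
Near \(\Zmer\) in \(\ZI\), let \(\nu_0\) be the split variation with
\[
 \Delta=2|u|^2u'/|u'|^2,\qquad \Delta'=-2u.
\]
It satisfies \eqref{eq:constraint}. By \eqref{eq:Zdot}, the variation
\(\nu=\Lambda\nu_0\) has
\begin{equation}\label{eq:zeta}
 \dot{\mathbf Z}=\Lambda(\zeta,0,2\eps^2\zeta),\qquad
 \zeta=2|u|^2\,u\times u'/|u'|^2.
\end{equation}
Put \(E=e+b(\nu_0)\).

\begin{lemma}\label{lem:cross}
The following hold for suitable constants \(a_0,\dots,a_4\).
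\begin{enumerate}
\item[(a)] With basic lifts, \(e=0\) on \(\ZII\cup\Zeq\), both for
\(\varphi\) and for \(h\). For \(h\), we have
\(e=a_1p_0+a_2q_0+O(|u'|^2)\) near \(\Zeq\).
\item[(b)] For the polynomial lift of \(h\), we have
\(E=(a_3p_0+a_4q_0)|u|^2+O(|u|^4)\).
\item[(c)] For \(\varphi\), we have \(E=a_0|u|^2Su'\cdot u+O(|u|^4)\).
\end{enumerate}
\end{lemma}

\begin{proof}
For every \(\gamma\), the function \(K_1^\gamma\) vanishes at coaxial
pairs. This proves the first assertion. For the assertions about \(h\), it
suffices to treat \(h_1,h_2\).

(a) On \(\ZI\), the function \(e\) depends only on \((p,\xi)\). It is
\(SO(3)\)-invariant and even in \(\xi\). Near \(\Zeq\), the orbits are the
level sets of the submersion \((p_0,\xi_0)\), and
\(p_0^2+\xi_0^2=|u'|^2\). Taylor's theorem gives the claim.

(b) For the polynomial lift, \(K_1^\gamma\) is linear in \(p\) at fixed
\(x,y\), because right-invariant derivatives of \(\bp\) are linear in
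\(p\). When \((v,v')=(u,u')\), the function \(K_1^0\) vanishes at every
base point, so moving the base point does not contribute to \(E\). Thus
\(E\) is a linear function of \(p\in L\), and is a combination of \(p_0\)
and \(\xi_0\). By invariance, the coefficients are smooth functions of
\(|u|^2\). The coefficient of \(\xi_0\) vanishes by evenness in \(\xi\).
That of \(p_0\) vanishes at \(u=0\), where \(\nu_0=0\) and \(e=0\).

(c) Here \(K_1^\gamma\) is independent of the base point. It vanishes on
the flats \eqref{eq:rotating}, that is, when \(v=u\) and
\(v'=u'-2\gamma u\). Therefore \(E=2|u|^2E'/|u'|^2\), where \(E'\) is the
derivative of \(K_1^0\) in the direction \(\dot v=u'\), with the other
momenta fixed. At \(u=0\), this variation stays among coaxial pairs, so
\(E'=0\). The function \(E'\) is linear in \(S\). By \eqref{eq:exact}, it
is invariant under the simultaneous action of \(O(3)\) on \(S,u,u'\). Since
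\(u\perp u'\), its linear part in \(u\) is a multiple of \(Su'\cdot u\).
\end{proof}

\subsection{Construction of the corrections}\label{sec:corrections}
\begin{proof}[Proof of Lemma~\ref{lem:corrections}]
We use \eqref{eq:L} and \eqref{eq:rotating}--\eqref{eq:invariants}.

On \(\ZI\), we have
\(\cL(Su'\cdot u)=-\frac12\tau^2\rho^2|u|^2Su'\cdot u\). On \(\ZII\), the
tangential components of \(Su'\cdot u\) vanish. A multiple of it serves as
\(k_0\).

Since \(Y\alpha_1\ne0\), a multiple of \(p_0|u|^2\) serves as \(k_1\). Its
tangential components vanish on \(\ZII\).

For \(k_2\), take
\[
 p_0|\bp\times\bq|^2\bigl(b_1|u'|^2+b_2\,u'\cdot v'+b_3|v'|^2+b_4\,u'\cdot v\bigr).
\]
The last term has zero tangential components on \(\ZI\). By choosing
\(b_1,b_2,b_3\), we can apply any homogeneous second-order operator with
constant coefficients in \((\alpha_1,\alpha_2)\) to
\(|u|^2|u'|^3\cos\alpha_1\sin^2\vartheta\). The required choice is
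provided by
\[
 (2\partial_{\alpha_1}+\partial_{\alpha_2})(2\partial_{\alpha_1}+3\partial_{\alpha_2})
 (\cos\alpha_1\sin^2\vartheta)=-2\cos\alpha_1.
\]
On \(\ZII^1\), we have \(p_0=0\). On \(\ZII^2\), the prefactor is a
function \(f\) of the angle of \(p\) alone. Let \(\ell_1\ne0\) and
\(\ell_2\) be the constant derivatives of this angle along \(X\) and \(Y\),
with \(u'=v=n\). Then
\(\cL k_2=\frac12\ell_2(b_1\ell_2-b_4\ell_1)f''\), and we take
\(b_4=b_1\ell_2/\ell_1\). Exchanging the factors gives \(k_3,k_4\).

For \(k_5\), choose a smooth, even, \(\pi/2\)-periodic function \(\chi\) of
mean one that vanishes near zero. Let \(\omega\) be the even
\(\pi/2\)-periodic solution of \(\omega''=1-\chi\) with \(\omega(0)=0\).
Choose a function \(\Gamma\) of the two-plane \(L\) which is invariant
under the half-turns, supported near \(L_1,L_2,L_3\), and equal to
\(|u'\times e_i|^2\) near \(L_i\). On \(M\), define \(\vartheta\) by
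\(\cos\vartheta=\langle p,q\rangle\), and put
\begin{align*}
 k'&=\chi(\vartheta)\,\Gamma(\operatorname{span}\{p,q\})
 \bigl(|\lambda_1u-\lambda_2v|^2+|\lambda_1u'-\lambda_2v'|^2\bigr),\\
 k''&=\frac{\omega(\vartheta)}{\sin^2\vartheta}\,|\bp\times\bq|^2|u'|^2.
\end{align*}
Both are smooth. For \(k'\), this holds because \(\chi\) vanishes near
\(q=\pm p\). For \(k''\), the quotient is smooth, even, and periodic, hence
a smooth function of \(\cos\vartheta\). Both vanish where \(p\perp q\).

On \(\ZI\), the field \(\lambda_2X+\lambda_1Y\) preserves \(\vartheta\).
Therefore
\[
 \cL k'=\tfrac12\chi\,(\lambda_2X+\lambda_1Y)^2\Gamma,\qquad
 \cL k''=\tfrac18\lambda_2^2(1-\chi)|u|^2|u'|^2.
\]
These vanish on \(\Zeq\cup\Zmer\). Under rotation with angular velocity
\(u\), the second derivative of \(\Gamma\) is \(2|u|^2(1+o(1))\) as
\(L\to L_i\). A suitable positive combination \(k_5\) of \(k'\) and \(k''\)
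thus has \(\cL k_5=2|u|^2(1+o(1))\) near \(\cT\). The invariance and
vanishing assertions follow from the formulas.
\end{proof}

\subsection{Fixing the amplitudes}
\begin{proposition}\label{prop:second}
The constants \(\mu_1,\mu_2,\mu_3,c_0,\dots,c_4,\Lambda\) can be chosen so
that the reduced second coefficient of \(\cK_M(H_{t,0})\) is positive on
\(\ZII\), and is at least \(c\,\dist(\cdot,\cT)^2\) on \(\ZI\) for some
\(c>0\).
\end{proposition}

\begin{proof}
\emph{The coefficients \(c_j\).} Near \(\Zmer\),
\[
 \zeta\cdot(u'\times Su')=-2|u|^2Su'\cdot u.
\]
By Lemmas~\ref{lem:corrections} and~\ref{lem:cross}, for any
\(\mu_1,\mu_2\) we can arrange
\begin{align}
 |e+\cL k|&\le C_0|u'|+C|u'|^2&&\text{near }\Zeq,\label{eq:eqcross}\\
 E+\cL k&=-\tfrac35\tau^3\,\zeta\cdot(u'\times Su')+O(|u|^4)&&\text{near }\Zmer.
 \label{eq:mercross}
\end{align}
The first line uses basic lifts, and the second uses polynomial lifts. Here
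\(c_0\) adjusts the term coming from \(\varphi\). Next, \(c_1,c_3\) cancel
the terms \(a_1p_0+a_2q_0\) at \(\Zeq\). Finally, \(c_2,c_4\) cancel the
remaining terms of order \(|u|^2\) at \(\Zmer\). The constants \(c_0\) and
\(C_0\) are independent of \(\mu_1,\mu_2\).

\emph{The orthogonal circles.} Use basic lifts. The formulas
\(h_2=p_0u\cdot v'\) and \(h_3=-q_0u'\cdot v\) show that
Lemma~\ref{lem:invisible} applies to \(h_2\) on \(\Zeq\cup\ZII^2\), and to
\(h_3\) on \(\Zeq\cup\ZII^1\). On \(\ZII\), expression
\eqref{eq:coefficient} is independent of \(\Lambda\), \(\mu_3\), and \(k\).
For \(\psi=h_1+\mu_1(h_2+h_3)\), its minimum is at least
\(\frac12d_0\mu_1^2-O(\mu_1)\) by \eqref{eq:margin}. Fix \(\mu_1\) so that
this is positive. For \(\psi=\varphi+h\), the minimum is then positive for
all large \(\mu_2\).

\emph{The equators.} Use basic lifts again, and put
\[
 \|\nu\|_*^2=|\dot w|^2+\tau^3\bigl(|\dot Z_1|^2+|\dot Z_2|^2\bigr).
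\]
By \eqref{eq:Zdot}, this does not involve \(\Lambda\), and it is a norm on
the normal spaces near \(\Zeq\). On \(\Zeq\), we have
\(\dot Z_3=2\eps^2\dot Z_1\), so \(\|\nu\|^2\le2\|\nu\|_*^2\). The last
equation in \eqref{eq:Zdot} gives
\(\Lambda|u'|\le C(|\dot Z_3|+\|\nu\|_*)\). Hence, near \(\Zeq\),
\[
 \cA\ge\tfrac12c_*\|\nu\|_*^2+c'\Lambda^2|u'|^2,
\]
with \(c'>0\) depending only on the background. Using \eqref{eq:eqcross}
and minimizing over \(\Lambda|u'|\), we get
\[
 \cB_\Pi(\nu)\ge\min_{\nu}\bigl(\tfrac12c_*\|\nu\|_*^2+b(\nu)+d\bigr)
 -\frac{(C_0+C|u'|)^2}{4c'}+\mu_3\cL k_5.
\]
The right side is continuous and independent of \(\Lambda\). On \(\Zeq\),
it is at least \(\frac12d_0\mu_2^2-O(\mu_2)-C_0^2/(4c')\). Fix \(\mu_2\)
large enough for this to be positive, and for the previous step. This fixes
\(c_1,\dots,c_4\). For any \(\mu_3\), we then have a positive lower bound
on a neighborhood of \(\Zeq\) that does not depend on \(\Lambda\).

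\emph{The meridians.} Use polynomial lifts. For \(\Pi\in\ZI\) near
\(\Zmer\), a normal vector \(\nu'\), and a vector \(z\perp u'\), define
\[
 \mathcal F_\Pi(z,\nu')=
 \cA\bigl(\dot w,\ \dot{\mathbf Z}+(z,0,2\eps^2z)\bigr)+b(\nu')+d
 -\tfrac35\tau^3z\cdot(u'\times Su').
\]
Here the dots refer to \(\nu'\), with \(\gamma\) fixed. This function does
not involve \(\Lambda\). On \(\Zmer\), equations \eqref{eq:lower},
\eqref{eq:meridian}, and \eqref{eq:definite} give
\[
 \mathcal F_\Pi\ge2c\bigl(|z|^2+\|\nu'\|^2+|u'\times Su'|^2\bigr)
\]
for some \(c>0\). Thus
\[
 r(\Pi)=\min_{z,\nu'}\bigl(\mathcal F_\Pi(z,\nu')-c|z|^2\bigr)
\]
is smooth near \(\Zmer\), and \(r\ge2c|u'\times Su'|^2\) on \(\Zmer\).
Since \(S\) has simple eigenvalues, \(|u'\times Su'|\) is comparable there
to \(\dist(\cdot,\cT)\).

The function \(r\) is invariant under the half-turns, so its derivatives
normal to \(\cT\) vanish on \(\cT\). Taylor expansion in \(u\) now gives
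\begin{equation}\label{eq:r}
 r\ge c''\dist(\cdot,\cT)^2-C|u|^2\qquad\text{near }\cT.
\end{equation}
Write \(\nu=\Lambda\nu_0+\nu'\). By \eqref{eq:zeta} and
\eqref{eq:mercross}, and because \(|\zeta|\) is comparable to \(|u|^3\),
\begin{align*}
 \cB_\Pi(\nu)
 &\ge\mathcal F_\Pi(\Lambda\zeta,\nu')-C|\Lambda\zeta||u|+\mu_3\cL k_5\\
 &\ge r(\Pi)-C'|u|^2+\mu_3\cL k_5.
\end{align*}
The last expression is independent of \(\Lambda\). By \eqref{eq:r}, we can
fix \(\mu_3\) so that it is at least \(c''\dist(\cdot,\cT)^2\) near
\(\cT\). It is positive on \(\Zmer\setminus\cT\). We obtain the desired
bound on a neighborhood of \(\Zmer\) that does not depend on \(\Lambda\).

\emph{The remaining planes.} Suppose that \(u,u'\ne0\) and
\(\dot w=\dot{\mathbf Z}=0\). Then \(\nu\) is split, and \eqref{eq:Zdot}
gives \(\Delta\in\R u\) and \(\Delta'+2\Lambda u\in\R u'\). The first
equation in \eqref{eq:constraint} forces \(\Lambda=0\), so
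\(\nu\in T\ZI\). Thus, on the compact complement of the two neighborhoods,
\(\cA\ge c(\Lambda^2+\|\nu\|^2)\). The other terms in
\eqref{eq:coefficient} are \(O(1+\Lambda+\|\nu\|)\). A sufficiently large
\(\Lambda\) completes the proof.
\end{proof}

\section{Completion of the construction}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Fix the constants as in Proposition~\ref{prop:second}.

\emph{The flats of \(H_{0,\sigma}\).} The difference
\(H_{0,\sigma}-\langle\lambda x,x\rangle\) depends only on \((J,J')\). For
a pair in \(\ZI\), its operator therefore takes a common value
\(\Omega(x)\) on \(x\) and \(y\). This value lies in the Lie algebra of
\(\{(g_1,g_2,g_1,g_2)\}\). Solve \(\Theta'\Theta^{-1}=\Omega(\Ad_\Theta x)\)
with \(\Theta(0)=1\). The proof of Lemma~\ref{lem:flat} shows that
\[
 \Theta(s_1+s_2)\exp(s_1\lambda_1x+s_2\lambda_2y)g_0
\]
is a horizontal flat whose planes belong to \(\ZI\). By \eqref{eq:bracket},
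both \(X\) and \(Y\) act on its momenta by
\begin{equation}\label{eq:drift}
 \dot u=\sigma S'u'\times u',\qquad
 \dot u'=\tau\rho\,u\times u'+\sigma S'u'\times u.
\end{equation}
Thus \(\cK_M(H_{0,\sigma})\) vanishes on \(\ZI\), together with its
derivatives at fixed base point. The projection \(\ZI\to M\) is a local
diffeomorphism over \(p\ne\pm q\). The full differential therefore vanishes
there, and by continuity on all of \(\ZI\).

The first variation in \(t\) also vanishes on \(\ZI\), for every small
\(\sigma\). Indeed, \(h\) has zero tangential components. The forms
\(\varphi^0\) and \(\partial_\gamma H^\gamma|_{\gamma=0}\) change sign when
\((x_1,x_2)\) and \((x_3,x_4)\) are exchanged. Their \((x,y)\)-components
therefore vanish, and their \((x,x)\)- and \((y,y)\)-components are
opposite functions of \(s_1+s_2\). So \eqref{eq:L} gives zero.

By Section~\ref{sec:minimum}, the normal minimum of \(\cK_M(H_{t,\sigma})\)
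along \(\ZI\) is \(t^2\cQ(t,\sigma,\Pi)\), with \(\cQ\) smooth for small
\(t,\sigma\).

\emph{The three remaining tori.} The cometric \(H_{t,0}\) is invariant
under the half-turns, so each \(T_i\) is totally geodesic. Its induced
cometric is constant in the two angles, so it is flat. The half-turn about
\(e_i\) acts by \(-1\) on the normal space in \(\cN\) of the planes of
\(T_i\). Hence \(\cK_M(H_{t,0})\) and its differential vanish on \(\cT\).
The tensor \(\partial_\sigma H_{t,\sigma}\) has constant tangential
components on \(T_i\), so the \(\sigma\)-derivative vanishes there too.
Consequently, for every small \(t\), the function
\((\sigma,\Pi)\mapsto\cQ(t,\sigma,\Pi)\) and its differential vanish on
\(\{0\}\times\cT\).

At \(t=0\), the only term of \(\cQ\) that involves \(\mu_4\) is
\[
 -\tfrac12\mu_4\,\sigma\,Y^2(S'u'\cdot u'),
\]
where \(Y\) acts by \eqref{eq:drift}. For \(\sigma=0\), the second
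derivative is \(O(|u|^2)\). At \(u=0\) and \(u'=e_i\), it equals
\[
 -2\tau\rho\,\sigma\,|e_i\times S'e_i|^2+O(\sigma^2)=-4\tau\rho\,\sigma+O(\sigma^2).
\]
The quadratic part of this term at \(\{0\}\times\cT\) is therefore
\(2\mu_4\tau\rho\,\sigma^2\). By Proposition~\ref{prop:second}, the Hessian
of \(\cQ(0,0,\cdot)\) is positive definite normal to \(\cT\). Fix \(\mu_4\)
so large that the Hessian of \(\cQ(0,\cdot,\cdot)\) is positive definite
normal to \(\{0\}\times\cT\) in \(\R\times\ZI\). The same then holds for
small \(t\). Away from \(\cT\), the function \(\cQ(0,0,\cdot)\) is
positive. It follows that
\[
 \cQ(t,\sigma,\cdot)>0\quad\text{on }\ZI
\]
for all sufficiently small \(t\) and all sufficiently small \(\sigma\ne0\).

\emph{The other planes.} For small \(t>0\), Proposition~\ref{prop:second}
shows that \(\cK_M(H_{t,0})>0\) on a fixed tube about \(\ZII\). Outside the
tubes about \(\ZI\) and \(\ZII\), the background curvature has a positive
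minimum. Thus \(\cK_M(H_{t,0})\) is positive on the compact complement of
the open tube about \(\ZI\). For fixed \(t\), this persists for small
\(\sigma\). Inside that tube, the previous step applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer \(j\ge1\). By \eqref{eq:H0}, we can choose \(\tau\) so small
that Theorem~\ref{thm:construction} applies and the metric of \(H^0\) is
within \(1/j\) of the round product in \(C^j\). Then choose \(t\), and
afterward \(\sigma\), so small that the metric of \(H_{t,\sigma}\) is
positively curved and within \(1/j\) of that of \(H^0\) in \(C^j\). As
\(j\to\infty\), these metrics converge smoothly to the round product.
\end{proof}

\end{document}
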